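\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\setenumerate[1]{label=(\alph*),itemsep=1pt}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Miss}{\operatorname{Miss}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\score}{\operatorname{score}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\title{Faster Approximate and Exact Decremental Matching\\ in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

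\begin{abstract}
We study how to keep a large matching in a general graph with $n$ vertices and $m$ edges while an adversary deletes edges. Assadi, Bernstein, and Dudeja \cite{ABD22} maintained a $(1-\eps)$-approximation in near-linear total time, with an exponential dependence on $1/\eps$. Later work made the dependence polynomial, but the exponents are large. The most recent bound is $\Ot(m\eps^{-8}+n\eps^{-47})$ \cite{Che26}.

We obtain total time $(m/\eps+n/\eps^2)\cdot n^{o(1)}$. The amortized update time is therefore $n^{o(1)}/\eps$ whenever $m\ge n/\eps$, and we get $n^{o(1)}/\eps^{3/2}$ at every density. These bounds use the recent almost-linear static matching algorithm as a black box. With ordinary augmenting paths in its place, our method maintains an \emph{exact} maximum matching in total time $\Ot(n^3)$. The algorithms are randomized and tolerate an adaptive adversary.
\end{abstract}

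\section{Introduction}

A dynamic graph algorithm keeps the solution of a graph problem up to date as the edges change. In the \emph{decremental} model, the graph starts with $n$ vertices and $m$ edges, and edges are only removed. The cost of an algorithm is its \emph{total update time} over the whole sequence, including preprocessing. Dividing by $m$ gives the amortized update time. Our task is to keep an explicit matching of size at least $(1-\eps)\mu(G)$, where $\mu(G)$ is the size of a maximum matching in the current graph.

For bipartite graphs, Bernstein, Probst Gutenberg, and Saranurak \cite{BPS20} achieved total time $\Ot(m\eps^{-4})$. This was improved to $\Ot(m\eps^{-3})$ and to $m^{1+o(1)}\eps^{-2}$ \cite{JJST22,BKSW24}, and the matching size alone can be tracked in time $m^{1+o(1)}/\eps$ \cite{BCK24}. The first near-linear bound for general graphs is the main theorem of Assadi, Bernstein, and Dudeja \cite{ABD22}, which gives $\Ot(m)\cdot 2^{O(1/\eps^2)}$. Chen, Sidford, and Tu \cite{CST25} then obtained $\Ot(m\eps^{-41})$ and $m^{1+o(1)}\eps^{-17}$. Combined with the rounding of \cite{BCD25}, their method gives $\Ot(m\eps^{-20}+n\eps^{-41})$, and Chen \cite{Che26} recently obtained $\Ot(m\eps^{-8}+n\eps^{-47})$. The last two results also allow weights.

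Our main theorem lowers the two exponents to $1$ and $2$. We write $\mu_0\le n/2$ for the maximum matching size of the initial graph.

\begin{theorem}\label{thm:main}
Let $G$ be an unweighted graph and let $\eps\in(0,1/2)$. A matching of size at least $(1-\eps)\mu(G)$ can be maintained under edge deletions in total time
\[
\left(\frac m\eps+\frac{\mu_0}{\eps^2}\right)\cdot n^{o(1)},
\]
with high probability against an adaptive adversary. More precisely, the algorithm spends $\Ot(m/\eps+\mu_0/\eps^2)$ time and solves static maximum matching instances of total size $\Ot(m/\eps+\mu_0/\eps^2)$.
\end{theorem}

The factor $n^{o(1)}$ comes only from the static algorithm, for which we use the recent preprint \cite{OAI26}. Our second theorem does not depend on that work.

\begin{theorem}\label{thm:exact}
A maximum matching of an unweighted graph can be maintained under edge deletions in total time $\Ot(m\mu_0+\mu_0^3)\le\Ot(n^3)$, with high probability against an adaptive adversary.
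\end{theorem}

For comparison, one augmenting path search per deletion costs $O(m^2)$, which is $O(n^4)$ in dense graphs. Algebraic algorithms maintain the exact matching size in about $n^{1.4}$ time per update \cite{BNS19}, or about $n^{3.4}$ in total. We also obtain bounds that do not involve the density.

\begin{corollary}\label{cor:uniform}
The total time in Theorem~\ref{thm:main} can be bounded by $n^{2+o(1)}/\eps$, and also by $m\cdot n^{o(1)}/\eps^{3/2}$. The total time in Theorem~\ref{thm:exact} can be bounded by $\Ot(m\mu_0^{3/2})$.
\end{corollary}

For dense graphs these results meet a known barrier. By a reduction of Dahlgaard \cite{Dah16}, total time $n^{3-\delta}$ for the exact problem, even in bipartite graphs, would give a truly subcubic algorithm for online Boolean matrix--vector multiplication, and hence for Boolean matrix multiplication. Taking $\eps=1/n$, the same is true of total time $n^{2+o(1)}/\eps^{1-\delta}$.

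Some questions remain. The natural goal is total time $m^{1+o(1)}/\eps$ for all graphs, and we reach it only when $m\ge\mu_0/\eps$. Also, because of the factor $n^{o(1)}$, Theorem~\ref{thm:main} does not replace the earlier polylogarithmic bounds when $\eps$ is a constant.

\section{High-Level Overview}

As in \cite{GP13}, we recompute the output only after about $\eps\mu(G)$ deletions. Assume for this section that $\mu(G)=\Theta(n)$. A \emph{phase} is a period in which $\mu(G)$ drops by $\Theta(\eps n)$, so there are $O(1/\eps)$ phases. Our budget lets us look at a typical edge only polylogarithmically often per phase.

\subsection{Previous Techniques}

The algorithms of \cite{BPS20,ABD22,JJST22,CST25,Che26} compute a well-spread fractional matching and rebuild it when it has lost value. Each rebuild reads the whole graph. Chen, Sidford, and Tu \cite{CST25} showed that this framework can be forced to rebuild $\Omega(\eps^{-2})$ times, so it cannot meet our budget.

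We keep one idea from \cite{ABD22}: solve the problem on a sparse sample, use the dual solution to learn which edges are missing, and take a union bound over laminar duals. Related sample-and-solve methods appear in \cite{Cla95,AG18,Ass24}. We also borrow two ideas from flow algorithms. Expander decompositions are used in \cite{BLN20} to find the edges whose slack has changed. Charging work to the logarithms of edge slacks or weights is central to \cite{BCK24,Li26}.

\subsection{Our Contribution: Tracking Slacks in the Presence of Blossoms}

A phase consists of \emph{rounds}. Each round computes a maximum matching in a subgraph $H$ with $\Ot(n)$ edges. If the matching is large, we output it. Otherwise we add an optimal dual of $H$ to a running sum. The \emph{slack} of an edge is its coverage by this sum minus the number of summands, plus a small initial value. If all slacks stay nonnegative, then after $\Ot(1/\eps)$ failed rounds the sum proves that $\mu(G)$ has dropped. So $H$ must contain the edges whose slack is in danger, and we must find them in $\Ot(n)$ amortized time per round.

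\paragraph{Keeping $H$ sparse.} Each edge gets a random floor, and it joins $H$ when its slack reaches the floor. A union bound over duals shows that only $\Ot(n)$ edges are at their floors at once. This requires the running sum to have a short description, so we keep it laminar. We show that an odd set $C$ can be uncrossed into a laminar dual in $\Ot(|C|)$ time.

\paragraph{Finding the slacks that change.} We group the edges by the order of magnitude of their slack and decompose each group into expanders. Without blossoms, the edges of an expander whose slack changes would cross a vertex partition. They would then be covered by vertices of small total degree, and a counter at each vertex would suffice. Blossoms break this argument, because a blossom can cut through an expander without changing any slack. We therefore \emph{dissolve} a blossom whose boundary is too large, replacing its dual by the value $1/2$ on each of its vertices. This adds $1/2$ to the objective and raises the slacks on the boundary. The floors rise as well, so the gain is permanent, and only $\Ot(n)$ dissolutions occur per $n$ deletions. The remaining blossoms interfere with few edges.

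\paragraph{Paying for the changes.} We add to $H$ a few random edges at each vertex of each expander. Up to an affordable error, many more slacks then rise than fall, and each edge pays for its own inspections as its slack doubles. The difficulty is that a blossom may swallow all the samples of a vertex while the other edges of that vertex stay uncovered. We control this using the Gallai--Edmonds decomposition and a heavy-child argument on a forest of its components.

\section{Preliminaries}

\paragraph{Notation.} All graphs are simple. The initial graph has no isolated vertices, $n$ exceeds a large constant, and $G$ denotes the current graph. The notation $\Ot(\cdot)$ hides only factors polylogarithmic in $n$. An event holds with high probability if it fails with probability $n^{-c}$, for a constant $c$ of our choice. The adversary may see all random bits used so far. An edge \emph{leaves} a vertex set if it has exactly one endpoint in the set.

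We reduce our theorems to a threshold problem on a graph with $\Ot(\mu(G))$ vertices. The reduction produces one restricted kind of insertion.

\begin{definition}
In a graph undergoing updates, a vertex is an \emph{anchor} if it has had two neighbours of degree one at all times so far. An \emph{attachment} takes a vertex that has been isolated at all times so far and joins it to some anchors.
\end{definition}

\begin{theorem}\label{thm:threshold}
Let $G$ be a graph on $N\le 3n$ vertices that undergoes attachments and $D$ edge deletions, and suppose that $O(m)$ edges are ever present. Let $k,g\ge1$ be integers. There is a data structure \textsc{Dec-Threshold}$(G,k,g)$ that answers $Q$ queries, $1\le Q\le n^3$, with the following guarantees, with high probability against an adaptive adversary.
\begin{enumerate}
\item A query either returns a matching of size greater than $k-g$, or returns \textsc{no} and stops the data structure. In the second case $\mu(G)<k$.
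\item It runs for $R\le Q+\Ot((N+D)/g)$ rounds. Each round computes a maximum matching of a subgraph $H$ with $\Ot(N)$ edges. This subgraph contains the surviving edges of the previous round's matching.
\item Apart from these computations, the total time is $\Ot(m+NR)$.
\end{enumerate}
\end{theorem}

Most of the paper is devoted to Theorem~\ref{thm:threshold}. We first derive the main results from it, using the next two lemmas. The first is proved in Appendix~\ref{app:reduction}.

\begin{lemma}\label{lem:reduction}
Let $G$ undergo edge deletions and let $W$ be a vertex cover of $G$. In total time $\Ot(m)$, one can maintain a graph $G'$ on $N=\Ot(|W|)$ vertices, $N\le 3n$, with the following properties.
\begin{enumerate}
\item $G'$ changes only by deletions and attachments, and $O(m)$ edges are ever present in it.
\item $\mu(G')=\mu(G)$. With high probability, a matching of $G'$ can be converted into a matching of $G$ of the same size in $\Ot(|W|)$ time.
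\end{enumerate}
\end{lemma}

Let $\Miss(H)$ be the set of vertices of $H$ that are missed by some maximum matching.

\begin{lemma}\label{lem:static}
Let $H$ be a graph and let $p=|V(H)|+|E(H)|$.
\begin{enumerate}
\item \cite{Edm65,GT85} Given a matching of $H$, in $\Ot(p)$ time one can either find an augmenting path, or conclude that the matching is maximum and compute $\Miss(H)$.
\item \cite{OAI26} There is an algorithm that always stops in $p^{1+o(1)}$ time and outputs a maximum matching of $H$ with probability at least $2/3$.
\end{enumerate}
\end{lemma}

Part (a) can verify the output of part (b), so $O(\log n)$ repetitions succeed with high probability.

\paragraph{Description of the algorithm for Theorems~\ref{thm:main} and~\ref{thm:exact}.}
The algorithm runs in \emph{stages} until no edges remain. A stage starts by computing a maximal matching. Let $\nu$ be its size, so that $\nu\le\mu(G)\le2\nu$, and apply Lemma~\ref{lem:reduction} with $W$ the set of its endpoints. Set $k=2\nu$. Set $g=\max\{1,\lfloor\eps\nu/8\rfloor\}$ for Theorem~\ref{thm:main} and $g=1$ for Theorem~\ref{thm:exact}.

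A stage consists of \emph{phases}, each of which runs a fresh copy of \textsc{Dec-Threshold}$(G',k,g)$. We query it at the start of the phase, and again whenever $g$ edges of the last output have been deleted. If it returns a matching, we convert it and output the result. If it returns \textsc{no}, we decrease $k$ by $g$. We then start a new phase if $k\ge\nu/2$, and a new stage otherwise.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exact}]
By Theorem~\ref{thm:threshold}(a), we always have $\mu(G)\le k+g-1$. The output has size at least $(k-g+1)-(g-1)$. For $g=1$ it is therefore maximum. For $g>1$ the ratio is at least $1-3g/k\ge1-\eps$, since $g\le\eps\nu/8$ and $k\ge\nu/2$.

A stage ends with $\mu(G)\le k+g-1<\nu/2+\nu/16$, so there are $O(\log n)$ stages. Fix one, and put $\lambda=\nu/g$. It has $O(\lambda)$ phases, $O(m)$ deletions, and $O(m/g)$ queries. Since $N=\Ot(\nu)$, it has $\Ot(m/g+\lambda^2)$ rounds in total. The total size of the graphs $H$ and the time for all other work are thus both
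\begin{equation}\label{eq:stage}
\Ot(m\lambda+\nu\lambda^2).
\end{equation}
For Theorem~\ref{thm:main} we have $\lambda=O(1/\eps)$, and we solve each $H$ by Lemma~\ref{lem:static}(b).

For Theorem~\ref{thm:exact} we have $\lambda=\nu$, and we solve each $H$ by augmenting the previous matching with Lemma~\ref{lem:static}(a). A phase with $D$ deletions has at most $N+D$ augmentations, and each search costs $\Ot(N)$. Summed over the stage, this is again within \eqref{eq:stage}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Since $\lambda\le\nu\le n$, the bound \eqref{eq:stage} is $\Ot(n^2\lambda)$. If $m/\nu\ge\sqrt\lambda$, it is also $\Ot(m\lambda^{3/2})$. Otherwise, we answer the $O(m/g)$ queries of the stage by computing a maximum matching of $G$ itself. This costs $m^2/g=m\lambda\cdot(m/\nu)\le m\lambda^{3/2}$, up to a factor $n^{o(1)}$. In the exact case we augment the previous matching, and the factor is polylogarithmic.
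\end{proof}

\section{Algorithm for Theorem~\ref{thm:threshold}}

From now on $G=(V,E)$ is the $N$-vertex graph of Theorem~\ref{thm:threshold}. We state three ingredients and then describe the data structure.

A \emph{laminar dual} $(y,z)$ gives each vertex $v$ a value $y(v)\in\frac12\mathbb Z_{\ge0}$, and each odd set $B$ with $|B|\ge3$ a value $z(B)\in\mathbb Z_{\ge0}$, so that the sets with $z(B)>0$ form a laminar family. Put
\[
yz(uv)=y(u)+y(v)+\sum_{B\ni u,v}z(B),\qquad
f(y,z)=\sum_vy(v)+\sum_B\frac{|B|-1}2\,z(B).
\]
Every matching $M$ satisfies $\sum_{e\in M}yz(e)\le f(y,z)$. The next lemma is proved in Appendix~\ref{app:laminar}.

\begin{lemma}\label{lem:laminar}
A laminar dual and its value $f(y,z)$ can be stored so that evaluating $yz(uv)$ or increasing one value $y(v)$ takes $\Ot(1)$ time. For any odd set $C$, an operation \textsc{Insert}$(C)$ produces a new laminar dual in $\Ot(|C|)$ time. It increases $f(y,z)$ by exactly $(|C|-1)/2$, decreases no value $y(v)$ or $yz(uv)$, and increases $yz(uv)$ by at least $1$ for all distinct $u,v\in C$.
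\end{lemma}

\begin{lemma}[Gallai--Edmonds, see {\cite[Section 3.2]{LP86}}]\label{lem:ge}
For a graph $H$, let $\mathcal C$ be the set of connected components of $H[\Miss(H)]$. Let $U$ be the set of vertices outside $\Miss(H)$ with a neighbour in $\Miss(H)$, and let $V_0$ be the set of remaining vertices.
\begin{enumerate}
\item $H[V_0]$ has a perfect matching, and so does $H[C]-v$ for every $C\in\mathcal C$ and $v\in C$.
\item Every nonempty $U'\subseteq U$ has neighbours in more than $|U'|$ members of $\mathcal C$.
\item $\mu(H)=|U|+|V_0|/2+\sum_{C\in\mathcal C}(|C|-1)/2$.
\end{enumerate}
\end{lemma}

We call the members of $\mathcal C$ simply \emph{components}. The volume $\vol(S)$ of a vertex set is the sum of its degrees. A graph is a \emph{$\phi$-expander} if at least $\phi\vol(S)$ edges leave every set $S$ that has at most half of the total volume.

\begin{lemma}[{\cite[Section 4]{BBP22}}, building on \cite{SW19}]\label{lem:expander}
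For some $\phi=1/\log^{O(1)}n$, one can maintain a partition of the edges of an $O(N)$-vertex graph into $\phi$-expanders that have $\Ot(N)$ vertices in total. Insertions and deletions take $\Ot(1)$ amortized time, with high probability against an adaptive adversary. Expanders are created and discarded explicitly, and in between they only lose edges.
\end{lemma}

\paragraph{Parameters.} Let $L=\lceil c_0\log_2n\rceil$ for a large constant $c_0$. Let $\eta$ be the largest power of two with $\eta\le1/(100L)$, and let $K=\lceil L^4/\phi\rceil$. We analyse the first $n^5$ rounds; the bound on $R$ will show that there are no others. During these rounds, all numbers we store are bounded by $n^{O(1)}$. Time is divided into \emph{epochs} of $N$ deletions each.

\paragraph{Slacks, classes and pieces.} We keep a laminar dual and the number $t$ of dual steps made so far. The \emph{slack} of $e$ is $s(e)=yz(e)-t$. Each edge has an integer \emph{class} $j(e)$, with $\log_2(1/\eta)\le j(e)\le J$ for some $J=O(\log n)$.

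The edges of class $j$ are stored in a bipartite graph $B_j$. It has a left and a right copy of each vertex, and the edge $uv$ with $u<v$ joins the left copy of $u$ to the right copy of $v$. We run Lemma~\ref{lem:expander} on each $B_j$. The expanders are called \emph{pieces} and their vertices are called \emph{nodes}. Degrees and volumes of nodes are measured inside their piece. Each node has a counter, which starts at $0$.

\paragraph{Dissolving components.} Let $\deg_j(v)$ be the number of edges of $G$ at $v$ that have class at most $j$. If $v$ lies in a component $C$, let $\out_j(v)$ be the number of those edges that leave $C$. Define
\[
\score_j(C)=\sum_{v\in C}\frac{\out_j(v)}{\deg_j(v)},
\]
where $0/0=0$. We estimate each fraction from $K$ fresh random edges. The component $C$ is \emph{dissolved} if the estimated score is at least $2\cdot2^j$ for some class $j$, and it is \emph{kept} otherwise. Singletons are always kept. The dissolved components and the set $V_0$ are the \emph{flat sets} of the round.

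Let $c(e)$ be half the number of components dissolved in the current epoch that $e$ leaves. We estimate it with a sketch. Each vertex has a vector $x_v\in\mathbb Z^K$. When $C$ is dissolved, we draw one uniform vector from $\{\pm1\}^K$ and add it to $x_v$ for all $v\in C$. Put $\hat c(uv)=\|x_u-x_v\|^2/(2K)$.

\begin{definition}[Guards]
A \emph{guard} is a triple $(e,b,r)$. To create one for $e$, we set $b=s(e)-\hat c(e)$ and then draw a fresh \emph{rank} $r\in\{0,\dots,L\}$ with $\Pr[r\le i]=2^{i-L}$. The \emph{ratio} and the \emph{depth} of the guard at any later time are
\[
\hat\rho=\frac{s(e)}{b+\hat c(e)}\qquad\text{and}\qquad\left\lfloor\frac{1-\hat\rho}{5\eta}\right\rfloor .
\]
If $b+\hat c(e)\le0$, the depth is $-\infty$.
\end{definition}

Guards implement the random floors. A guard starts with ratio $1$, and its edge is \emph{flagged} when we notice that the depth has reached the rank.

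\begin{definition}[Parts]\label{def:parts}
Fix a round and a piece $X$ of class $j$. A vertex $v$ of a kept component $C$ is a \emph{$j$-hub}, or just a hub, if $\deg_j(v)\ge2|C|$. We split the nodes of $X$ into the following \emph{parts}:
\begin{enumerate}
\item one part with the left copies of vertices of $U$ and the right copies of hubs;
\item one part with the right copies of vertices of $U$ and the left copies of hubs;
\item for each flat set, one part with the copies of its vertices;
\item for each kept component, one part with the copies of its non-hubs.
\end{enumerate}
Fix a part of largest volume, and let $S_X$ be the set of nodes outside it. An edge of $X$ is \emph{crossing} if its endpoints lie in different parts.
\end{definition}

\paragraph{Description of \textsc{Dec-Threshold}.} The data structure is given in Algorithm~\ref{alg:threshold}. It also keeps a queue of edges. An edge is queued whenever it enters a piece, either because it was filed or because the expander decomposition moved it. At the end of the initialization, of every update, and of every round that does not return, we call \textsc{Check} on queued edges until the queue is empty.

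A call to \textsc{File} from \textsc{Check} is a \emph{promotion}, and a call from \textsc{New-Epoch} is a \emph{demotion}. A promotion raises the class, so classes never decrease within an epoch.

\begin{algorithm}[ht]
\caption{\textsc{Dec-Threshold}$(G,k,g)$}\label{alg:threshold}
\begin{algorithmic}[1]
\State Set $y,z,t$ to zero and $M\gets\emptyset$. Call \textsc{New-Epoch}, then \textsc{File} every edge.
\Procedure{File}{$e$}
\State Give $e$ the class $j$ with $4\cdot2^j\le s(e)<8\cdot2^j$, and move it to $B_j$.
\EndProcedure
\Procedure{Check}{$e$}
\State If $s(e)\ge16\cdot2^{j(e)}$, call \textsc{File}$(e)$.
\State If $e$ has no guard that was created in its current class, create one.
\State Flag $e$ if one of its guards has depth at least its rank. Otherwise unflag $e$.
\EndProcedure
\Procedure{New-Epoch}{}
\State Discard all guards and flags. For all $v$, set $x_v\gets0$ and add $2/\eta$ to $y(v)$.
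\State \textsc{File} every edge $e$ that just lost a guard and has $s(e)<3\cdot2^{j(e)}$.
\EndProcedure
\Procedure{Update}{}
\State On an attachment, \textsc{File} the new edges.
\State On a deletion of $e$, unflag $e$ and remove it from $M$ and $B_{j(e)}$.
\State After every $N$-th deletion, call \textsc{New-Epoch}.
\EndProcedure
\Procedure{Query}{}
\Loop\Comment{One round}
\State Every node of every piece samples $K$ of its edges, uniformly and independently.
\State Let $H$ be the graph on $V$ formed by the sampled edges, the flagged edges, and $M$.
\State $M\gets$ a maximum matching of $H$. If $|M|>k-g$, \Return $M$.
\State Compute $U,V_0,\mathcal C$ for $H$. Decide which components to dissolve, and update the sketch.
\State Add $1$ to $y$ on $U$, and add $1/2$ to $y$ on every flat set.\Comment{The dual step}
\State Call \textsc{Insert}$(C)$ for every kept component $C$, and set $t\gets t+1$.
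\State If $f(y,z)<kt$, \Return \textsc{no} and stop.
\State For every piece $X$, increment the counters of the nodes in $S_X$.
\State If a counter in a class-$j$ piece reaches $\eta2^j$, reset it and queue the edges of its node.
\State Queue all flagged edges.
\EndLoop
\EndProcedure
\end{algorithmic}
\end{algorithm}

The analysis has two main lemmas, proved in Sections~\ref{sec:rounds} and~\ref{sec:checks}.

\begin{lemma}\label{lem:rounds}
With high probability:
\begin{enumerate}
\item every edge has nonnegative slack at all times;
\item there are $\Ot(N)$ flagged edges at the start of every round;
\item $O(N\log^2n)$ components are dissolved in each epoch.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:checks}
With high probability, \textsc{File} and \textsc{Check} are called $\Ot(m+NR)$ times.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
By Lemma~\ref{lem:rounds}(a), every edge has $yz(e)\ge t$. Hence $t\mu(G)\le f(y,z)$, and the answer \textsc{no} implies $\mu(G)<k$.

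By Lemmas~\ref{lem:laminar} and~\ref{lem:ge}(c), a dual step adds $\mu(H)\le k-g$ to $f(y,z)$, plus $1/2$ for each dissolved component. Starting an epoch adds $2N/\eta$. There are at most $1+D/N$ epochs, so Lemma~\ref{lem:rounds}(c) gives
\[
f(y,z)\le(k-g)t+\Ot(N+D).
\]
A round that does not return makes a dual step and ends with $f(y,z)\ge kt$. There are therefore $\Ot((N+D)/g)$ such rounds, and at most $Q$ others. The bound on $|E(H)|$ follows from Lemmas~\ref{lem:expander} and~\ref{lem:rounds}(b).

We store the edges at each vertex by class, and the edges at each node, in balanced search trees. Excluding the matching computation and the work on queued edges, a round then takes $\Ot(N)$ time. An edge has at most $J$ guards, so \textsc{File} and \textsc{Check} take $\Ot(1)$ amortized time. \textsc{New-Epoch} takes $\Ot(N)$ time, plus $\Ot(1)$ per discarded guard, which we charge to the check that created it. Lemma~\ref{lem:checks} completes the proof.
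\end{proof}

\section{Proof of Lemma~\ref{lem:rounds}}\label{sec:rounds}

We first record that our two estimates are accurate, and we assume this from then on.

\begin{observation}\label{obs:estimates}
With high probability, the following hold throughout.
\begin{enumerate}
\item A dissolved component has $\score_j(C)\ge2^j$ for some class $j$. A kept component has $\score_j(C)\le4\cdot2^j$ for all classes $j$.
\item Every pair $e$ of vertices has $|\hat c(e)-c(e)|\le\eta\,c(e)/10$.
\end{enumerate}
\end{observation}

\begin{proof}
The estimated score, multiplied by $K$, is a sum of independent indicators with mean $K\score_j(C)$. So (a) follows from the Chernoff bound.

For (b), fix a pair $uv$ and an epoch. Each dissolved component that separates $u$ from $v$ adds a fresh uniform sign vector to $x_u-x_v$, however the component was chosen. For independent uniform $\xi_1,\dots,\xi_i\in\{\pm1\}^K$ and $\delta\in(0,1)$, we have $\|\xi_1+\dots+\xi_i\|^2=(1\pm\delta)iK$ with probability $1-2e^{-\Omega(\delta^2K)}$ \cite{Ach03}. Take $\delta=\eta/10$ and a union bound over pairs, epochs, and $i$.
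\end{proof}

Consider a dual step. Let $w(v)$ be $1$ on $U$, $1/2$ on flat sets, and $0$ on kept components. Define
\[
a(uv)=w(u)+w(v)+[\,u,v\text{ lie in the same kept component}\,]-1 .
\]
By Lemma~\ref{lem:laminar}, the step changes $s(e)$ by at least $a(e)$. Let $\Delta c(e)\in[0,1]$ be the change in $c(e)$.

\begin{observation}\label{obs:step}
\leavevmode
\begin{enumerate}
\item Every edge has $a(e)-\Delta c(e)\ge-1$. Every edge of $H$ has $a(e)-\Delta c(e)\ge0$.
\item An edge that is not crossing has $a(e)=\Delta c(e)=0$.
\item From one check of $e$ until the next, $e$ is crossing in at most $2\eta2^{j(e)}$ dual steps.
\end{enumerate}
\end{observation}

\begin{proof}
If $e$ lies inside a component or inside $V_0$, then $a(e)=\Delta c(e)=0$. For any other edge, $a(e)-\Delta c(e)+1$ is a sum over the two endpoints. An endpoint contributes $1$ if it is in $U$, $1/2$ if it is in $V_0$, and $0$ if it is in a component. If such an edge belongs to $H$, it has an endpoint in $U$. This proves (a).

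An edge inside a part either lies inside a component or $V_0$, or joins $U$ to a kept component. This proves (b). For (c), note that $e$ stays in one piece between checks. A crossing edge has an endpoint in $S_X$, so one of its two counters is incremented.
\end{proof}

Next we consider attachments. The edge at a vertex of degree one is always sampled. So an anchor is covered by every maximum matching of $H$ and has a neighbour in $\Miss(H)$. It therefore lies in $U$ in every dual step. An isolated vertex is always a kept singleton. It follows that a newly attached edge has $s(e)\ge4/\eta$ and $c(e)=0$.

The initial edges have slack $4/\eta$. As long as slacks are nonnegative, a demoted edge has slack at least $4/\eta$ too. So every class satisfies $2^j\ge1/\eta$, and $\eta2^j$ is a positive integer.

Put $\theta_r=1-(5r+3)\eta$, which lies in $[0.9,1]$ for every rank $r$. The next lemma implies Lemma~\ref{lem:rounds}(a).

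\begin{lemma}\label{lem:invariants}
At all times, every edge $e$, with class $j$, satisfies the following.
\begin{enumerate}
\item Each guard $(e,b,r)$ has $s(e)\ge\theta_r(b+c(e))$, and its depth is at most $r$.
\item $s(e)\ge2\cdot2^j$.
\item $c(e)\le2s(e)$ and $c(e)\le33\cdot2^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on time and omit the argument $e$. Consider a guard created when the slack was $s_0$. At that time $c\le2s_0$ by (c), so $b+c=s_0+c-\hat c\ge0.99s_0$ and $c\le3(b+c)$. Both inequalities persist as $c$ grows. Throughout the life of the guard, we thus have
\begin{equation}\label{eq:guard}
b+c\ge0.99s_0\qquad\text{and}\qquad b+\hat c=(1\pm0.3\eta)(b+c).
\end{equation}

(a) Consider the last check at which the guard had $\hat\rho\ge1-5r\eta$. One exists, since the check that created the guard qualifies. By \eqref{eq:guard}, at that check $s/(b+c)\ge\theta_r+2\eta$. If $j'$ is the class of $e$ at the end of that check, then
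\[
s-\theta_r(b+c)\ge\frac{2\eta}{\theta_r+2\eta}\,s\ge2\eta s\ge4\eta2^{j'}.
\]
A dual step changes the left side by at least $a-\Delta c$. By Observation~\ref{obs:step}, the left side loses at most $2\eta2^{j'}$ until the next check. That check and all later ones see depth at least $r$ and flag $e$. From then on $e$ belongs to $H$, so the left side does not decrease. It therefore stays nonnegative. By \eqref{eq:guard} we also get $\hat\rho\ge\theta_r-0.3\eta>1-5(r+1)\eta$, so the depth is at most $r$.

(b) Consider the last time that $e$ was filed, or lost its guards without being demoted. At that time $s\ge3\cdot2^j$. The slack stays above $2.9\cdot2^j$ until the next check, which creates a guard. If $e$ was promoted, the promoting check itself creates the guard. Afterwards, (a) and \eqref{eq:guard} give $s\ge0.9\cdot0.99\cdot2.9\cdot2^j>2\cdot2^j$.

(c) Until the first check of $e$ in an epoch, $c\le2\eta2^j\le\eta s$. That check creates a guard with $b\ge0$, and afterwards (a) gives $s\ge0.9c$. This proves the first bound. Every check ends with $s<16\cdot2^j$, and hence with $c\le32\cdot2^j$. Before the next check, $c$ grows by at most $2\eta2^j$.
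\end{proof}

The next proof combines a martingale with a union bound, as in the analysis of sampling from adaptive streams \cite{BY20}.

\begin{proof}[Proof of Lemma~\ref{lem:rounds}(b)]
A \emph{state} is a possible value of $(y,z,t,(x_v)_{v\in V})$. Since $z$ is laminar, a state is described by $\Ot(N)$ bits. A state assigns a depth to every guard $(e,b,r)$, and this depth does not depend on $r$.

Fix an epoch, a state $\omega$, and $i\in\{1,\dots,L\}$. Consider the guards created so far in this epoch whose depth in $\omega$ is $i$. Let $A$ count those of rank $i$, and let $A'$ count those of smaller rank. Whether a guard is considered is decided before its rank is drawn. Moreover, $\Pr[r=i]=\Pr[r<i]$ and $\frac32+\frac49<2$. So $(3/2)^{A-2A'}$ is a nonnegative supermartingale that starts at $1$. The probability that $A-2A'$ ever exceeds $\beta$ is thus at most $(2/3)^\beta$. By a union bound, with high probability $A\le2A'+\Ot(N)$ at all times, for all epochs, states, and $i$.

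Now let $\omega$ be the actual state at the start of a round. By Lemma~\ref{lem:invariants}(a), the guards counted by $A'$ belong to edges deleted in this epoch. So $A'\le NJ$ and $A=\Ot(N)$. Every flagged edge was last checked in the state $\omega$, so it has a guard whose depth equals its rank. With high probability no guard ever gets rank $0$. Summing over $i$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rounds}(c)]
Fix an epoch, a class $j$, and a vertex $v$. Once $v$ has been in a dissolved component, it is not an anchor and has not always been isolated, so it receives no new edges. For the rest of the epoch, the set of edges at $v$ of class at most $j$ only shrinks. Number these edges $e_1,e_2,\dots$ in reverse order of their departure from the set. While $e_i$ is in the set, $\deg_j(v)\ge i$.

By Lemma~\ref{lem:invariants}(c), $e_i$ leaves at most $66\cdot2^j$ dissolved components while it is in the set. The total contribution of $v$ to $\score_j(C)$, over all dissolved $C$ in the epoch, is therefore at most $\sum_i66\cdot2^j/i=O(2^j\log n)$. So only $O(N\log n)$ dissolved components have $\score_j(C)\ge2^j$. Now sum over $j$ and apply Observation~\ref{obs:estimates}(a).
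\end{proof}

\section{Proof of Lemma~\ref{lem:checks}}\label{sec:checks}

Fix a dual step, with its graph $H$ and the sets $U,V_0,\mathcal C$. Call an edge \emph{rising} if $a(e)>0$ and \emph{falling} if $a(e)<0$. We show that, apart from a small exceptional set, the rising edges of a piece $X$ pay for both the falling edges and the volume of $S_X$.

\subsection{A Forest on the Components}

For distinct vertices $v$ and $x$, put $Y(v,x)=\Miss(H-v-x)$, and put $Y(v,\bot)=\Miss(H-v)$. These sets depend only on $H-v$.

\begin{lemma}\label{lem:forest}
There is a rooted forest $T$ with vertex set $\mathcal C$, whose edges are in bijection with $U$, such that the following hold for every $C\in\mathcal C$ and $v\in C$.
\begin{enumerate}
\item If a component $C'$ is in a different tree than $C$, then $C'\subseteq Y(v,\bot)$.
\item If $x\in U$ is an edge on the path of $T$ from $C$ to $C'$, then $C'\subseteq Y(v,x)$.
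\item For every $x\in U\cup\{\bot\}$, the vertex $v$ has no $H$-neighbour in $Y(v,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ge}(b) and Hall's theorem, we can assign to the vertices of $U$ distinct adjacent components. The unassigned components are the roots of $T$. Let $U'$ be the set of vertices of $U$ that are not yet edges of $T$. If $U'$ is nonempty, Lemma~\ref{lem:ge}(b) gives some $x\in U'$ adjacent to a component that is already in $T$. We use $x$ as an edge from that component to the component assigned to $x$, and repeat.

Now re-root the trees at any components, and choose any one vertex in each new root. Match each vertex of $U$ to a neighbour in the child component of its edge. By Lemma~\ref{lem:ge}(a) and (c), this extends to a matching of size $\mu(H)$ that misses the chosen vertices. Choosing $v$ and a vertex $u\in C'$ proves (a).

For $x\in U$ we have $\mu(H-x)=\mu(H)-1$, while $\mu(H-v)=\mu(H)$. Hence $\mu(H-v-x)=\mu(H)-1$. The same construction in the forest $T-x$ gives a matching of this size that misses $v$, $x$, and any given $u\in C'$. This proves (b).

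A neighbour of $v$ in $Y(v,\bot)$ would give a matching of size $\mu(H)+1$. A neighbour in $Y(v,x)$ would give a matching of size $\mu(H)$ that misses $x$. Both are impossible, which proves (c).
\end{proof}

For each non-leaf of $T$, call one child with a largest subtree \emph{heavy} and the other children \emph{light}.

\begin{definition}
An edge $vu$ of class $j$, with $v$ in a kept component $C$, is \emph{exceptional} in each of the following cases:
\begin{enumerate}
\item $v$ is not a $j$-hub and $u\notin C$;
\item $v$ is a $j$-hub and $u\in C$;
\item $v$ is a $j$-hub and $u$ lies in a component in the subtree of a light child of $C$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:exceptional}
There are $O(2^jN\log n)$ exceptional edges of class $j$.
\end{lemma}

\begin{proof}
A kept component $C$ has $\score_j(C)\le4\cdot2^j$. Its non-hubs have $\deg_j(v)<2|C|$, so they account for at most $8\cdot2^j|C|$ edges of kind (a). Since $G$ is simple, each hub adds at least $1/2$ to the score. So $C$ has at most $8\cdot2^j$ hubs, and at most $8\cdot2^j|C|$ edges of kind (b). Finally, a vertex $u$ lies in the subtree of a light child of at most $\log_2N$ components. It is therefore the lower end of at most $8\cdot2^j\log_2N$ edges of kind (c).
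\end{proof}

\subsection{Main Lemma for One Piece}

\begin{lemma}\label{lem:piece}
Let $X$ be a piece with $p$ rising edges, $q$ falling edges, and $h$ exceptional edges. With high probability,
\[
\vol(S_X)\le\frac{4(p+h)}{\phi}\qquad\text{and}\qquad q\le\frac p{250}+2h .
\]
\end{lemma}

\begin{proof}
Write $S=S_X$. Every part contained in $S$ has at most half of the volume of $X$. So there are at least $\phi\vol(S)/2$ crossing edges, and each has an endpoint in $S$. We single out two sets of crossing edges:
\begin{itemize}[itemsep=1pt]
\item $E_1$ consists of the non-exceptional edges of $X$ that join hubs of different kept components;
\item $E_2$ consists of the edges of $X$ that leave a flat set and have no endpoint in $U$.
\end{itemize}
Every other crossing edge is rising or exceptional. To see this, suppose first that it has an endpoint in $U$. Its other endpoint is not a hub, since the edge is crossing. If that endpoint is in $U$ or in a flat set, the edge is rising, and otherwise it is exceptional of kind (a). Suppose next that it has no endpoint in $U$. If it has an endpoint in a flat set, it belongs to $E_2$. If it lies inside a kept component, one endpoint is a hub and it is exceptional of kind (b). If it joins two kept components, it is exceptional or belongs to $E_1$.

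\emph{Bounding $E_1$.} Fix a node of $X$ that is a copy of a vertex $v$, and fix $x\in(V\setminus\{v\})\cup\{\bot\}$. The samples of this node are edges at $v$, so they are independent of $H-v$, and hence of $Y(v,x)$. If more than an $L/K$ fraction of the edges of the node end in $Y(v,x)$, then the probability that no sample does is at most $e^{-L}$. By a union bound, we may assume that this happens for no node and no $x$.

Now take a node of $S$ that is a copy of a hub $v\in C$, and an edge $vu\in E_1$ at this node. The component of $u$ is not in the subtree of a light child of $C$. So it is in another tree, or it is reached from $C$ through the parent edge or the heavy-child edge. By Lemma~\ref{lem:forest}(a) and (b), $u$ lies in one of at most three sets $Y(v,x)$ with $x\in U\cup\{\bot\}$. By Lemma~\ref{lem:forest}(c), no sample of the node ends in these sets. Summing over $S$, we get
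\[
|E_1|\le\frac{3L}{K}\vol(S).
\]

\emph{Bounding $E_2$.} Let $\Delta$ be a power of two. Call an edge of $X$ a \emph{$\Delta$-edge} if the smaller degree of its two nodes lies in $[\Delta,2\Delta)$. Consider a fixed set $F$ of $\Delta$-edges, and assign each of them to its endpoint of smaller degree. A node with $\ell$ assigned edges samples none of them with probability at most $e^{-K\ell/(2\Delta)}$. So no edge of $F$ is sampled with probability at most $e^{-K|F|/(2\Delta)}$.

Label each node with ``$U$'', with ``kept'', or with the index of its flat set. The set $F_\Delta$ of $\Delta$-edges in $E_2$ is determined by the labels of the nodes of degree at least $\Delta$. Outside $S$, all left nodes share one label and all right nodes share one label. Let $i$ be the number of nodes of $S$ with degree at least $\Delta$. If $i=0$, then $F_\Delta$ is empty. For each $i\ge1$, the set $F_\Delta$ belongs to a family of $n^{O(i)}$ sets that is fixed before the sampling.

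No edge of $E_2$ belongs to $H$, because every edge of $H$ that leaves a component or $V_0$ ends in $U$. A member of the family with more than $2\Delta Li/K$ edges avoids the sample with probability at most $e^{-Li}$. By a union bound over $i$ and the family, with high probability
\[
|F_\Delta|\le\frac{2\Delta Li}{K}\le\frac{2L}{K}\vol(S).
\]

\emph{Combining the bounds.} There are $O(\log n)$ values of $\Delta$. By the choice of $K$, we get $|E_1|+|E_2|\le\phi\vol(S)/1000$. Counting crossing edges now gives
\[
\frac{\phi\vol(S)}2\le p+h+\frac{\phi\vol(S)}{1000},
\]
which proves the first inequality. Falling edges are crossing by Observation~\ref{obs:step}(b). So $q\le h+|E_1|+|E_2|\le h+(p+h)/250$, which proves the second.
\end{proof}

\subsection{Counting the Calls}

\begin{proof}[Proof of Lemma~\ref{lem:checks}]
Let $P^+$ be the sum of $2^{-j(e)}$ over all dual steps and all edges $e$ rising in that step. Define $P^-$ in the same way for falling edges. Lemmas~\ref{lem:exceptional} and~\ref{lem:piece} give
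\begin{equation}\label{eq:minus}
P^-\le P^+/250+\Ot(NR).
\end{equation}

Let $\Phi$ be the number of calls to \textsc{File}. Each call begins a \emph{stay} of an edge in a class $j$, with slack at least $4\cdot2^j$. A stay that ends in a demotion ends with slack below $3\cdot2^j$, so it contains at least $2^j$ falling steps. Hence there are at most $P^-$ demotions. By Lemma~\ref{lem:invariants}(b), a demotion lowers the class by exactly one. Since promotions raise the class, there are at most $P^-+O(mJ)$ of them. Thus
\[
\Phi\le2P^-+O(mJ).
\]

Consider a stay in class $j$ with $p$ rising steps and $q$ falling steps. A rising step adds at least $1/2$ to the slack, a falling step removes at most $1$, and nothing else lowers it. At the last check that leaves the edge in this stay, its slack is below $16\cdot2^j$. At most $2\eta2^j$ rising steps follow that check. So $p\le2q+33\cdot2^j$. Dividing by $2^j$ and summing over all stays,
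\[
P^+\le2P^-+33\Phi\le68P^-+O(mJ).
\]
Together with \eqref{eq:minus}, this shows that $P^+$, $P^-$, and $\Phi$ are all $\Ot(m+NR)$.

Edges are queued for three reasons. By Lemma~\ref{lem:expander}, edges enter pieces $\Ot(m+\Phi)$ times. By Lemma~\ref{lem:rounds}(b), flagged edges are queued $\Ot(NR)$ times. Finally, a counter in a class-$j$ piece is reset once per $\eta2^j$ increments, and the degree of its node never grows. We can therefore charge the edges queued by counters to the dual steps, at the rate $\vol(S_X)/(\eta2^j)$ for each piece $X$. By Lemmas~\ref{lem:exceptional} and~\ref{lem:piece}, the total charge is $\Ot(P^++NR)$.
\end{proof}

\appendix

\section{Reduction to Few Vertices}\label{app:reduction}

The vertex sparsification used in \cite{ABD22} leaves $O(\mu(G)/\eps)$ vertices, which is too many for our bounds. We use a dynamic version of a standard kernelization idea instead: vertices of a cover that can be given private neighbours outside the cover are easy to match.

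\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
We keep a growing set $A$ of \emph{active} vertices, initially $W$. For $w\in W$, let $d(w)$ be the number of its inactive neighbours. This number never increases. Let $W_1=\{w\in W:d(w)>0\}$, and for $w\in W_1$ let $\hat d(w)$ be the largest power of two that is at most $d(w)$.

Every inactive vertex has a \emph{load}, initially $0$. At the start, and whenever $\hat d(w)$ changes, we add $1/\hat d(w)$ to the load of each inactive neighbour of $w$. While some inactive vertex has load above $1/(8L)$, we activate it. Each $w$ distributes load $O(\log n)$ times, and less than $2$ units each time. So $O(|W|L\log n)$ vertices are ever activated, and the total time is $\Ot(m)$.

The graph $G'$ consists of $G[A]$ and two new pendant neighbours for each $w\in W_1$. We reserve enough isolated vertices for future activations, and never more than $n-|A|$. When a vertex is activated, all its neighbours are in $W_1$ and have been there from the start. Adding its edges is therefore an attachment. When a vertex leaves $W_1$, we delete its two pendant edges. This proves (a).

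For (b), a matching of $G$ becomes a matching of $G'$ if we replace its edges to inactive vertices by pendant edges. For the converse, it suffices to give the vertices of $W_1$ distinct inactive neighbours. Every inactive vertex $u$ satisfies
\[
\sum_{w:\,wu\in E}\frac1{d(w)}\le\frac1{8L},
\]
and in particular $d(w)\ge8L$ for all $w\in W_1$.

Let each $w\in W_1$ sample $L$ inactive neighbours, uniformly and independently. Fix $w$. The number of samples of other vertices that land on inactive neighbours of $w$ has mean at most $d(w)/8$. By the Chernoff bound, it reaches $d(w)/2$ with probability at most $(e/4)^{d(w)/2}\le2^{-L}$. If it does not, then with probability at least $1-2^{-L}$ some sample of $w$ was drawn by no other vertex. We assign that sample to $w$. This succeeds for all $w$ with high probability and takes $\Ot(|W|)$ time.
\end{proof}

\section{Maintaining a Laminar Dual}\label{app:laminar}

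The two uncrossing steps below are classical; see \cite{Sch03}. We apply them in an order in which almost all changes cancel.

\begin{proof}[Proof of Lemma~\ref{lem:laminar}]
View $z$ as a multiset of odd sets. Singletons have no effect on $f$ or $yz$, and we discard them when they appear. Two odd sets $B$ and $C'$ can be uncrossed as follows.
\begin{itemize}[itemsep=1pt]
\item If $|B\cap C'|$ is odd, replace $B$ by $B\cap C'$ and $C'$ by $B\cup C'$.
\item If $|B\cap C'|$ is even, replace $B$ by $B\setminus C'$ and $C'$ by $C'\setminus B$, and add $1$ to $y$ on $B\cap C'$.
\end{itemize}
In both cases the new sets are odd, $f(y,z)$ is unchanged, and no value $yz(uv)$ decreases.

\emph{The new dual.} Represent the laminar family by a tree. Its leaves are the single vertices, its inner members are the sets with $z(B)>0$, and it has an artificial root $\top$ that contains all vertices. Call a member \emph{marked} if it contains an odd number of vertices of $C$. In particular, $\top$ is marked. Let $\Gamma(B)$ be the union of the marked children of $B$. Since all children have odd size, $|\Gamma(B)|$ is odd exactly when $B$ is marked.

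Start with $C'=C$, and uncross $C'$ with one copy of each inner member $B\ne\top$, children before parents. By induction, $B\cap C'=\Gamma(B)$ when $B$ is reached. Afterwards $C'$ contains $B$ if $B$ is marked, and avoids $B$ otherwise. So the copy of a marked $B$ becomes $\Gamma(B)$. The copy of an unmarked $B$ becomes $B\setminus\Gamma(B)$, and $y$ rises by $1$ on $\Gamma(B)$. At the end $C'=\Gamma(\top)$, and we add this set to $z$.

Each member of the tree has produced at most one new set, and that set is a union of its children. So the new family is laminar. The result has the required values of $f$ and $yz$, because it was obtained by adding $C$ and uncrossing.

\emph{The net change.} Call a member \emph{branching} if it is $\top$ or has at least two marked children. An unmarked member that is not branching has no marked child, and its copy is unchanged. A marked inner member that is not branching passes its copy to its only marked child. These moves cancel along every chain of marked members, except at the top of the chain. The net change therefore consists of the following, for each branching $B$:
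\begin{enumerate}
\item every marked child of $B$ that is not a leaf loses one copy;
\item if $B$ is marked, then $\Gamma(B)$ gains one copy;
\item if $B$ is unmarked, then $B$ loses one copy, $B\setminus\Gamma(B)$ gains one, and $y$ rises by $1$ on $\Gamma(B)$.
\end{enumerate}
Every marked member contains a vertex of $C$. So there are $O(|C|)$ branching members, and they have $O(|C|)$ marked children in total.

\emph{Implementation.} Order the vertices so that every member of the tree is an interval. Between consecutive vertices $u$ and $v$, store the \emph{gap} $\sum_{B\ni u,v}z(B)$. Keep the gaps and the values $y(v)$ in a balanced search tree. It supports cutting and pasting intervals, range addition, range minimum, and finding the nearest gap below a given value, each in $O(\log n)$ time.

For any $u$ and $v$, the sum $\sum_{B\ni u,v}z(B)$ is the minimum gap $\gamma$ between them, which gives $yz(uv)$. The lowest member containing both is the maximal interval around them whose gaps are all at least $\gamma$. Its child containing $u$ is the maximal interval around $u$ whose gaps are all greater than $\gamma$.

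To insert $C$, sort it by position and apply these queries to its consecutive pairs. This finds every member with at least two children that meet $C$, together with those children. The children of $\top$ that meet $C$ are found in the same way, with $\gamma=0$. Counting vertices of $C$ identifies the branching members and their marked children. Inside each branching member, move the marked children to the front. All gaps between children of one member are equal, so we can keep them correct during these moves. Every set in (a)--(c) is now an interval. We locate all these intervals first, and then carry out the changes by $O(|C|)$ range additions.
\end{proof}

\end{document}
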